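# Near-Linear Inapproximability of the I/O Complexity of Computation Graphs, Even with Extra Memory

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask whether any efficient method can estimate the I/O complexity of an arbitrary computation graph. Earlier hardness results depend on the precise size of fast memory. If that size may grow by a polylogarithmic factor, graphs of bounded out-degree admit a polylogarithmic approximation. We prove that general graphs admit essentially none. Fix $\varepsilon>0$. Unless NP has randomized subexponential-time algorithms, no polynomial-time algorithm can distinguish $n$-vertex graphs that need at most $n^{\varepsilon}$ non-trivial I/Os with fast memory $M$ from graphs that need at least $n^{1-\varepsilon}$ even with recomputation and fast memory $2^{(\log n)^{1-\varepsilon}}M$. The graphs have in-degree two, so $3n$ I/Os always suffice and the exponent of the gap is optimal. When recomputation is allowed on both sides, the out-degree can also be two. When inputs and outputs are charged, we obtain a gap of $n^{1/2-\varepsilon}$. The main ingredient is a quasi-random probabilistically checkable proof with arbitrarily small amortized free bit complexity, in which a few honest proofs cover every test.

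## 1 Introduction

Moving data between a cache and main memory often costs more than computing on it. An I/O lower bound tells a programmer or a compiler when to stop looking for a better evaluation order. Since such bounds are laborious to prove by hand, one would like a program that reads any computation graph and reports a good bound. Jain and Zaharia [19] gave such a program, based on Laplacian eigenvalues, and showed that it comes within a logarithmic factor of the truth on the Fast Fourier Transform. The question behind this line of work is whether some efficient method comes close on *every* graph.

To be meaningful, the question must allow slack in the memory size $M$, since I/O bounds are mostly used to understand how cost scales with $M$. With slack, the evidence so far has been positive. Carpenter et al. [7] approximate the optimal I/O within a polylogarithmic factor using polylogarithmically more memory. Their theorem assumes bounded out-degree, however. This excludes computations that reuse a value many times, such as matrix multiplication.

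We show that for general graphs the answer is no (Section 6). Assume that NP has no randomized subexponential-time algorithms, as the randomized Exponential Time Hypothesis implies. Then every polynomial-time lower bound method reports at most $n^\varepsilon$ on some $n$-vertex graphs whose true I/O is at least $n^{1-\varepsilon}$. Likewise, every polynomial-time scheduler spends at least $n^{1-\varepsilon}$ on some graphs whose true I/O is at most $n^\varepsilon$. Both statements survive a change in memory size by the almost polynomial factor $2^{(\log n)^{1-\varepsilon}}$. Under a similar assumption on coNP, good lower bounds do not even have short certificates.

Our graphs are simple. They consist of many independent tasks, each reading a subset of a shared pool of inputs. Scheduling them amounts to covering a hypergraph by a few sets that fit in memory. We first construct a hypergraph in which either a suitable random half of the vertices contains each hyperedge with probability at least $p$, or no three quarters of the vertices contain more than a $p^C$ fraction of the hyperedges. Here $C$ is an arbitrarily large constant (Section 4). We then amplify the gap in cost and the gap in memory together (Section 5).

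## 2 Related Work

Hong and Kung [18] introduced the red-blue pebble game and the method of cutting an execution into segments, which we use in Section 6. Automatic lower bounds have been derived from graph spectra [19] and, for programs with regular loop structure, from geometric inequalities [10, 25]. None of these methods has an approximation guarantee on arbitrary graphs. For bounded out-degree and no recomputation, Carpenter et al. [7] lose a factor $O(\log^{3/2}n)$ in both I/O and memory. We show that dropping either restriction makes the problem inapproximable within $n^{1-\varepsilon}$.

Demaine and Liu [8] proved that the exact game is PSPACE-complete. Papp and Wattenhofer [26] ruled out ratios below 2 under the Unique Games Conjecture. The closest result to ours is by Böhnlein, Papp and Yzelman [5], who rule out every finite ratio, and additive error $n^{1-\varepsilon}$, unless P = NP. These results give the algorithm exactly the memory of the optimum. The memory needed for zero I/O is hard to approximate within any constant under the Small-Set Expansion Hypothesis [2], but it can be approximated within a polylogarithmic factor [24]. Thus the distinction between zero and nonzero I/O cannot give hardness in our range.

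Our hypergraph is a quasi-random PCP in the sense of Khot [21]. In his construction, half of the proof contains about a $2^{-(q-1)}$ fraction of the query tuples in one case and about $2^{-q}$ in the other. Later work enlarges the ratio of these fractions [23, 14]. We need the ratio of their *logarithms* to be unbounded. We also need to cover all tuples, because a schedule must perform every task.

We borrow several tools. Queries indexed by the edges of a graph come from Samorodnitsky and Trevisan [27] (see also [16]), smoothness from Khot [20], and noise made of products of polynomials from [9, 22]. Lemma 3 is a variant of the rank arguments of Guruswami, Ren and Tang [13]. Randomizing the honest proof to obtain a cover follows Feige and Kilian [12], and sampling from a product follows Berman and Schnitger [3]. Appendix A is a standard arithmetization in the spirit of [1]. The main new step is the query distribution of Section 4.3. It uses a graph of large girth to place uniformly distributed queries in nearly independent tables while keeping their joint rank small.

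## 3 Computation Graphs and I/O Model

We use the model of [19]. A computation graph $G$ is a directed acyclic graph with $n$ vertices. Its sources are inputs and its sinks are outputs. Fast memory holds $M$ values and slow memory is unbounded. To evaluate a vertex, its parents must be in fast memory, along with a free cell for the result. Each transfer between the two memories is one I/O. The first read of each input is free, as is reporting an output.

Let $J^*(G,M)$ be the minimum number of I/Os when each vertex is evaluated once. Let $J^{\rm rec}(G,M)\le J^*(G,M)$ be the minimum when vertices other than inputs may be recomputed. Both are nonincreasing in $M$, and we round fractional memory sizes down. If the in-degree is at most two and $M\ge3$, then $J^*(G,M)\le 3n$.

### 3.1 Approximation Task

Fix $0<\varepsilon<1/2$ and put $K_\varepsilon(n)=2^{(\log n)^{1-\varepsilon}}$, with logarithms in base two. Call a pair $(G,M)$

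- *cheap* if $J^*(G,M)\le n^\varepsilon$, and
- *costly* if $J^{\rm rec}(G,K_\varepsilon(n)M)\ge n^{1-\varepsilon}$.

The task is to tell these cases apart. We show that it is hard under the assumption used in [21]:
$$\mathrm{NP}\not\subseteq\bigcap_{\gamma>0}\mathrm{BPTIME}\big(2^{n^\gamma}\big).\tag{A}$$
All reductions start from a 3-coloring instance with $\nu$ vertices, where $\nu$ is sufficiently large. Asymptotic notation refers to $\nu\to\infty$ with the constant parameters fixed.

## 4 A Covering Gap via Overlapping Subspaces

In this section we build the basic hypergraph. We first encode a coloring by polynomials. We then attach a table to each subspace of a fixed dimension, and define hyperedges that meet many tables. Finally, we count the hyperedges inside an arbitrary set.

### 4.1 Labels and Tables

The following lemma is proved in Appendix A.

**Lemma 1.** *Fix an integer $s\ge2$ and let $D=4s+2$. From a 3-coloring instance one can construct, in polynomial time,*

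- *a field $\mathbb F$ of characteristic two and size $Q$, with $\nu\le Q\le\nu^{O(1)}$;*
- *a dimension $h=\Theta(\nu^{1/s})$;*
- *degree bounds, each at most $D$, for a tuple $P$ of $k=O(\nu^{2/s})$ unknown polynomials on $\mathbb F^h$;*
- *polynomial equations $\Phi(x,P(x))=0$, each of degree at most three in $P(x)$.*

*Call a tuple of polynomials on a subspace* valid *if it obeys the degree bounds and satisfies the equations at every point of that subspace. Then:*

1. *If the instance is colorable, there is a valid tuple on $\mathbb F^h$.*
2. *Suppose it is not colorable, and fix $\rho\ge2$. Assign valid tuples $P_H$ to some of the $\rho$-dimensional linear subspaces $H$. Choose $(H,H',x)$ uniformly subject to $\dim(H\cap H')=\rho-1$ and $0\ne x\in H\cap H'$. The probability that both subspaces are assigned and $P_H(x)=P_{H'}(x)$ is $o(1)$, uniformly over assignments.*

The Grassmann graph joins two $a$-dimensional subspaces of $\mathbb F^b$ when they meet in dimension $a-1$. Its eigenvalues are $Q^{i+1}[a-i][b-a-i]-[i]$ for $0\le i\le\min(a,b-a)$, where $[i]=(Q^i-1)/(Q-1)$ [6, Theorem 9.3.3]. Every nontrivial eigenvalue is therefore at most $1/Q$ times the degree. So for a uniform edge $(H,H')$ and any real function $F$,
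$$\mathbb E\,F(H)F(H')\le(\mathbb EF)^2+\mathbb E[F^2]/Q.\tag{1}$$

**Constants.** Given a positive integer $C$ and $0<\gamma<1$, set
$$R=12C+8,\qquad d=2R,$$
and apply Lemma 1 with an integer $s>3d/\gamma$. Fix a simple graph $\Gamma$ with $f$ vertices, $q\ge Rf$ edges and girth greater than $dD+2$. Such graphs exist [11]. Put $\rho=2d+q$ and $p=2^{-3f}$.

**Notation.** A *label* on a subspace $H$ is a pair $(P,r)$. Here $P$ is a tuple of polynomials on $H$ obeying the degree bounds, and $r\in\mathbb F_2^g$ is an auxiliary string. We take $g=\kappa+2f+3$, where $2^\kappa$ is the number of such tuples on a subspace of dimension $\rho+1$. A label is valid if $P$ is.

The labels on $H$ form a vector space over $\mathbb F_2$. Let $S_i(H)$ be the space of $\mathbb F_2$-valued functions of degree at most $i$ on it, and write $S(H)=S_d(H)$. Let $I(H)\subseteq S(H)$ consist of the functions that vanish on all valid labels. For $U\subseteq H$, restriction of labels is linear and surjective, so we regard $S(U)$ as a subspace of $S(H)$. A function is *$x$-local* if it is an $\mathbb F_2$-affine function of $(P(x),r)$.

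### 4.2 Linear Functionals

Fourier coefficients on $S(H)$ are indexed by linear functionals $\varphi:S(H)\to\mathbb F_2$, with characters $\chi_\varphi(u)=(-1)^{\varphi(u)}$. We need two facts about these functionals. The first is that a few random points detect them.

**Lemma 2.** *Let $x,x_1,\dots,x_d$ be independent uniform points of $H$.*

1. *A nonzero functional on $S_1(H)$ vanishes on all $x$-local functions with probability at most $D/Q$.*
2. *A nonzero functional on $S(H)$ vanishes on $S(\mathrm{span}(x_1,\dots,x_d))$ with probability at most $dD/Q$.*

*Proof.* A functional $\psi$ on $S_1(H)$ is determined by $\psi(1)$ and by its action on linear functions, which is evaluation at some label $(P,r)$. If it vanishes on the $x$-local functions, then $\psi(1)=0$, $r=0$ and $P(x)=0$. In that case $P\neq0$, and part 1 follows from the Schwartz–Zippel lemma.

For part 2, products of $d$ affine functions span $S(H)$, so $\varphi(\ell_1\cdots\ell_d)=1$ for some such product. Apply part 1 to the factors in turn. At step $i$, except with probability $D/Q$, we can replace $\ell_i$ by an $x_i$-local function and keep the value 1. ∎

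The *rank* of $\varphi$ is the rank of the bilinear form $(\ell,w)\mapsto\varphi(\ell w)$ on $S_1(H)\times S_{d-1}(H)$. Call $\varphi$ *decodable* if it is nonzero, has rank at most $R$, and vanishes on $I(H)$.

**Lemma 3.** *Each decodable $\varphi$ has a set $L(\varphi)$ of at most $2^R$ valid labels with the following property. If decodable functionals $\varphi$ on $S(H)$ and $\varphi'$ on $S(H')$ have the same nonzero restriction to $S(U)$, where $U\subseteq H\cap H'$, then some label in $L(\varphi)$ and some label in $L(\varphi')$ agree on $U$.*

*Proof.* Let $\mathcal N\subseteq S_1(H)$ be the left kernel of the bilinear form. Suppose that $1\in\mathcal N$. Then $\varphi$ vanishes on $S_{d-1}(H)$, so $\varphi(t_1\cdots t_d)=1$ for some distinct coordinates $t_i$. The matrix with entries $\varphi(t_i\prod_{l\ne j}t_l)$ is then the $d\times d$ identity. This contradicts $d>R$.

Hence $1\notin\mathcal N$, and the common zeros of $\mathcal N$ form a nonempty affine subspace $Z$ of dimension at most $R-1$. Choose affine coordinates in which $\mathcal N$ is spanned by coordinate functions. If $u\in S(H)$ vanishes on $Z$, each of its monomials contains one of these coordinates, so $\varphi(u)=0$. Thus $\varphi(u)$ depends only on $u|_Z$, and
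$$\varphi(u)=\sum_{\lambda\in L(\varphi)}u(\lambda)\qquad\text{for some }L(\varphi)\subseteq Z.$$

Suppose $\lambda\in L(\varphi)$ is invalid. Some bit of some $\Phi(x,P(x))$ is then a function of degree at most three that is 1 at $\lambda$ and 0 on all valid labels. Multiply it by a polynomial of degree at most $R-1$ that indicates $\lambda$ within $Z$. The product lies in $I(H)$ and has $\varphi$-value 1, a contradiction.

Finally, the restrictions to $U$ of the labels in $L(\varphi)$ and $L(\varphi')$ all lie in an affine subspace of dimension at most $2R-1$. Since $\varphi$ is nonzero on $S(U)$, some label on $U$ has an odd number of preimages in $L(\varphi)$. Its indicator within that affine subspace extends to a function in $S(U)$. Applying $\varphi'$ to this function shows that the label also has an odd number of preimages in $L(\varphi')$. ∎

### 4.3 The Hypergraph

The vertex set is
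$$\mathcal V=\{(H,u):\dim H=\rho,\ u\in S(H)\}.$$
We generate a random hyperedge in four steps.

1. Choose uniformly random linearly independent vectors $x_0,\dots,x_{2d}$ and $z_e$, $e\in E(\Gamma)$, in $\mathbb F^h$. Call them the *basis*. Let $W$ be their span, let $U=\mathrm{span}(x_0,\dots,x_{2d})$, and let $H_e$ be the span of all of them except $z_e$.

2. Expand polynomials on $W$ in the coordinates of this basis. The bits of their coefficients, together with the bits of $r$, are coordinates for the labels on $W$. The multilinear monomials $\mu$ of degree at most $d$ in these bits form a basis of $S(W)$. Let $\sigma(\mu)$ be the set of edges $e$ such that $\mu$ uses a bit from the coefficient of a term involving the $z_e$-coordinate. Independently for each $\mu$, choose $\alpha_\mu:V(\Gamma)\to\mathbb F_2$ uniformly among the functions that are constant on each component of $(V(\Gamma),\sigma(\mu))$. Put
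$$a_v=\sum_\mu\alpha_\mu(v)\,\mu,\qquad u_e=a_v+a_{v'}\quad\text{for }e=vv'.$$

3. Choose independent uniform $x_0$-local functions $\ell_1,\dots,\ell_f$. Independently for each $e$, choose $\eta_e$ uniformly from the *noise space*
$$I(H_e)+\ell_1S_{d-1}(H_e)+\dots+\ell_fS_{d-1}(H_e).$$

4. Output $\{(H_e,u_e+\eta_e):e\in E(\Gamma)\}$.

Note that $|\sigma(\mu)|\le dD$. The space $S(H_e)$ is spanned by the monomials with $e\notin\sigma(\mu)$, and $S(U)$ by those with $\sigma(\mu)=\emptyset$. In particular, given the basis,
$$\text{adding an element of }S(U)\text{ to any one }a_v\text{ preserves the joint law of }(a_v)_v.\tag{2}$$

The $q$ functions $u_e$ span a space of dimension at most $f$. The next lemma shows that each nevertheless lies in its own table and is uniform there.

**Lemma 4.** *Fix the basis and a vertex $v$ of $\Gamma$. The functions $u_e$ with $e\ni v$ are independent, and each is uniform in $S(H_e)$.*

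*Proof.* Fix a monomial $\mu$. If $e\in\sigma(\mu)$, the coefficient of $\mu$ in $u_e$ is zero. Let $v_1,\dots,v_t$ be the neighbors of $v$ along edges outside $\sigma(\mu)$. The vertices $v,v_1,\dots,v_t$ lie in distinct components of $\sigma(\mu)$, since otherwise $\Gamma$ would have a cycle of length at most $dD+2$. So the coefficients $\alpha_\mu(v)+\alpha_\mu(v_i)$ are independent uniform bits. ∎

Call an outcome *balanced* if, for every tuple $P$ on $W$, at least a $p$ fraction of the strings $r$ satisfy
$$a_v(P,r)=0\ \text{ for all }v,\qquad\ell_i(P,r)=0\ \text{ for all }i.\tag{3}$$

**Lemma 5.** *The outcome is balanced with probability at least $1/2$.*

*Proof.* Fix the basis and $P$. The coefficients of $1,r_1,\dots,r_g$ in the $2f$ functions of (3) are uniform, and independent of each other and of the remaining coefficients. So the events (3), as $r$ varies, are pairwise independent and have probability $2^{-2f}\ge2p$. By Chebyshev's inequality, fewer than a $p$ fraction occur with probability at most $2^{2f+2-g}$. Take a union bound over the $2^\kappa$ tuples $P$. ∎

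### 4.4 Counting Hyperedges inside a Set

**Lemma 6.** *If the instance is not colorable, every $X\subseteq\mathcal V$ with $|X|\le\frac34|\mathcal V|$ contains the random hyperedge with probability at most $(2q+1)2^{-Rf/4}$.*

*Proof.* All $o(1)$ terms below are uniform in $X$. Let $X_H:S(H)\to\{0,1\}$ be the indicator of $X$ in the table of $H$, and let $m(H)$ be its mean. Define
$$Y_e(u)=\mathbb E_{\eta_e}X_{H_e}(u+\eta_e).$$
This function takes values in $[0,1]$ and is determined by $H_e$, $x_0$ and the $\ell_i$. Its Fourier expansion keeps exactly those terms of $X_{H_e}$ whose functional vanishes on the noise space. The probability to be bounded is $\mathbb E\prod_eY_e(u_e)$. By telescoping,
$$\mathbb E\prod_eY_e(u_e)=\mathbb E\prod_em(H_e)+\sum_e\mathbb E\Big[\big(Y_e(u_e)-m(H_e)\big)\prod_{e'\ne e}F_{e'}(u_{e'})\Big].\tag{4}$$
In each summand, every $F_{e'}$ is either $Y_{e'}$ or the constant $m(H_{e'})$.

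*Step 1: the main term.* Given $W$, the $H_e$ are within total variation distance $o(1)$ of independent uniform hyperplanes of $W$. Let $\bar m(W)$ be the average of $m$ over the hyperplanes of $W$. Two independent hyperplanes coincide with probability $o(1)$, and otherwise form a uniform edge of the Grassmann graph. By (1), $\bar m(W)$ has variance $o(1)$. Its mean is at most $3/4$, so
$$\mathbb E\prod_em(H_e)\le(3/4)^q+o(1)\le2^{-Rf/4}.$$

Now fix a summand of (4), with $e=vv'$. Put $\tau=2^{-Rf/2}$. Let $\mathcal L(H)$ be the set of decodable $\varphi$ with $|\widehat X_H(\varphi)|\ge\tau$. Parseval's identity gives
$$|\mathcal L(H)|\le\tau^{-2},\qquad\sum_{\varphi\in\mathcal L(H)}|\widehat X_H(\varphi)|\le\tau^{-1}.$$
Write $Y_e-m(H_e)=\Lambda+\Psi$, where $\Lambda$ collects the Fourier terms indexed by $\mathcal L(H_e)$. Then $|\Psi|\le1+\tau^{-1}=O(1)$. We bound the contributions of $\Psi$ and $\Lambda$ separately.

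*Step 2: the Fourier coefficients of $\Psi$.* Fix $H_e$ and a functional $\varphi$ of rank greater than $R$. The functionals $\ell\mapsto\varphi(\ell w)$ on $S_1(H_e)$ include a space of dimension $R+1$. By Lemma 2 and a union bound, this space restricts injectively to the $x_0$-local functions with probability $1-o(1)$. For $\varphi$ to vanish on the noise space, the whole space must annihilate every $\ell_i$. This has probability at most $2^{-Rf}+o(1)$.

Every term of $\Psi$ has either rank greater than $R$ or coefficient smaller than $\tau$ in absolute value. Therefore
$$\mathbb E\sum_\varphi\widehat\Psi(\varphi)^4\le\tau^2+2^{-Rf}+o(1)=2\cdot2^{-Rf}+o(1).\tag{5}$$

*Step 3: the contribution of $\Psi$.* Let $w$ be uniform in $S(\mathrm{span}(x_1,\dots,x_d))$, and let $w'$ be uniform in $S(\mathrm{span}(x_{d+1},\dots,x_{2d}))$. By (2), we may add $w$ to $a_v$ and $w'$ to $a_{v'}$. No edge other than $e$ contains both $v$ and $v'$. So, with the original choices fixed, the integrand has the form
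$$\Psi(u_e+w+w')B(w)B'(w'),\qquad|B|,|B'|\le1.$$
Apply Cauchy–Schwarz in $w$ and in $w'$, and then average. Since $u_e$ is uniform by Lemma 4, the fourth power of the contribution is at most
$$\mathbb E\,\Psi(u)\Psi(u+w)\Psi(u+w')\Psi(u+w+w'),\tag{6}$$
where $u$ is uniform in $S(H_e)$ given everything else.

Condition on $H_e$, $x_0$ and the $\ell_i$. This fixes $\Psi$. At a cost of $o(1)$, we may take $x_1,\dots,x_{2d}$ to be independent uniform points of $H_e$. Then $w$ and $w'$ are independent and identically distributed. By Lemma 2, $0\le\mathbb E\chi_\varphi(w)\le dD/Q$ for every $\varphi\ne0$. Hence every real function $F$ with $|F|=O(1)$ satisfies
$$\mathbb E\,F(u)F(u+w)\le(\mathbb EF)^2+o(1).$$
Apply this to $F(u)=\Psi(u)\Psi(u+w')$, whose mean is $\sum_\varphi\widehat\Psi(\varphi)^2\chi_\varphi(w')$. The square of this mean, averaged over $w'$, is at most $\sum_\varphi\widehat\Psi(\varphi)^4+o(1)$. By (5) and (6), the contribution of $\Psi$ is at most $2^{1/4}2^{-Rf/4}+o(1)$.

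*Step 4: the contribution of $\Lambda$.* This time add a uniform $w\in S(U)$ to $a_v$, and set
$$B(w)=\prod_{e'\ni v,\ e'\ne e}F_{e'}(u_{e'}+w).$$
Averaging over $w$ first bounds the contribution by
$$\tau^{-1}\,\mathbb E\max_{\varphi\in\mathcal L(H_e)}\big|\widehat B(\varphi|_{S(U)})\big|,\tag{7}$$
where an empty maximum is zero.

Condition on $W$, the $x_i$, the $\ell_i$, and the pairs $(H_{e'},u_{e'})$ for the other edges $e'\ni v$. This fixes $B$. By Lemma 4, these $u_{e'}$ give no further information about $H_e$. So $H_e$ is a uniform hyperplane of $W$ containing $U$, conditioned on its normal lying outside the span of fewer than $q$ given normals. Since $\dim W/U=q$, this condition has probability at least $1/2$.

For a functional $\psi$ on $S(U)$, let $\pi(\psi)$ be the probability that $\psi$ is the restriction of a member of $\mathcal L(H)$, where $H$ is a uniform hyperplane of $W$ containing $U$. By Cauchy–Schwarz and Parseval, (7) is at most
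$$2\tau^{-1}\,\mathbb E\sum_\psi\pi(\psi)|\widehat B(\psi)|\le2\tau^{-1}\Big(\mathbb E\sum_\psi\pi(\psi)^2\Big)^{1/2}\le2\tau^{-2}\sqrt\theta.$$
Here $\theta$ is the probability that, for two independent such hyperplanes $H$ and $H'$, some members of $\mathcal L(H)$ and $\mathcal L(H')$ have the same restriction to $S(U)$.

We claim that $\theta=o(1)$. With probability $1-o(1)$, we have $H\ne H'$ and, by Lemma 2, every member of $\mathcal L(H)$ is nonzero on $S(U)$. Independently for each $H$, pick a uniform label from $\bigcup_{\varphi\in\mathcal L(H)}L(\varphi)$ if this set is nonempty. It has at most $2^R\tau^{-2}$ elements. By Lemma 3, with probability at least $(\theta-o(1))\tau^44^{-R}$, the two hyperplanes are distinct and their labels agree at $x_0$. Given $H\ne H'$, the triple $(H,H',x_0)$ has the distribution in Lemma 1, by symmetry under $\mathrm{GL}_h(\mathbb F)$. That lemma proves the claim.

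Each summand of (4) is therefore at most $2\cdot2^{-Rf/4}$ for large $\nu$. Adding the main term finishes the proof. ∎

**Theorem 7 (Covering Gap).** *For every positive integer $C$ and every $0<\gamma<1$, there are a constant $p\le1/4$, with $1/p$ an integer, and an algorithm running in time $2^{\nu^\gamma}$ with the following behavior. It maps a 3-coloring instance to a set $\mathcal V$ and an explicit distribution on nonempty subsets of $\mathcal V$, called hyperedges.*

1. *If the instance is colorable, there is a random set of size $|\mathcal V|/2$ that contains each hyperedge with probability at least $p$.*
2. *Otherwise, every family of hyperedges of probability greater than $p^C$ covers more than $\frac34|\mathcal V|$ vertices.*

*Proof.* Use the distribution of Section 4.3, conditioned on a balanced outcome. If $P$ is valid on $\mathbb F^h$, choose $r$ uniformly and let
$$X_r=\{(H,u):u(P|_H,r)=0\}.$$
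This set contains exactly half of each table. When (3) holds for $(P|_W,r)$, every $u_e$ and every $\eta_e$ vanishes at this label, so the hyperedge lies in $X_r$. This proves part 1. Part 2 follows from Lemmas 5 and 6, since
$$2(2q+1)2^{-Rf/4}\le2^{2f-Rf/4}=p^C.$$

A label on $W$ has $O(\nu^{2/s}\log\nu)$ bits. So a vertex, or an entire outcome, is described by $O(\nu^{3d/s})$ bits. We can enumerate these and test validity and balance by brute force in time $2^{O(\nu^{3d/s})}\le2^{\nu^\gamma}$. ∎

## 5 Amplifying the Gap

We now enlarge the ratio between $1/2$ and $3/4$, which will become the slack in memory. We also make the hyperedges far more numerous than the vertices.

Let $N=|\mathcal V|$ and $\beta=p^C$. Define
$$\Omega_{L,j}=\{(I,y):I\subseteq\{1,\dots,L\},\ |I|=j,\ y\in\mathcal V^I\}.$$
A sequence of hyperedges $(E_1,\dots,E_L)$ *covers* $(I,y)$ if $y_l\in E_l$ for all $l\in I$. We give sequences the product distribution.

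**Lemma 8.** *Suppose that part 2 of Theorem 7 holds. Let $t\ge0$ be an integer. If a family $\mathcal F$ of sequences has probability greater than*
$$b(L,t)=\sum_{i<t}\binom Li\beta^{L-i},$$
*then for every $j$ it covers at least $\binom tj(3N/4)^j$ elements of $\Omega_{L,j}$.*

*Proof.* We induct on $L$, as in the proof of the Sauer–Shelah lemma. The cases $t=0$ and $j=0$ are immediate. For $L=0<t$ the hypothesis cannot hold. In the remaining cases, we use
$$b(L,t)=\beta\,b(L-1,t)+b(L-1,t-1).$$

Let $\mathcal F_E$ be the family of continuations of a first hyperedge $E$. If some $\mathcal F_E$ has probability greater than $b(L-1,t)$, we are done by induction. Otherwise, call $E$ *heavy* if $\mathcal F_E$ has probability greater than $b(L-1,t-1)$. By the recurrence, the heavy hyperedges have total probability greater than $\beta$. They therefore cover more than $3N/4$ vertices.

One heavy hyperedge gives at least $\binom{t-1}j(3N/4)^j$ covered elements with $1\notin I$. Each vertex in a heavy hyperedge gives at least $\binom{t-1}{j-1}(3N/4)^{j-1}$ covered elements having that vertex as $y_1$. Adding these counts proves the lemma. ∎

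**Theorem 9 (Hypergraph Covering).** *Fix a positive integer $A$ and $\delta,\gamma\in(0,1)$. A randomized algorithm running in time $2^{\nu^\gamma}$ maps a 3-coloring instance to positive integers $T$ and $M_0$, a set $\Omega$, and a list of $m=T^A$ nonempty subsets of $\Omega$, called tasks. Here $T\to\infty$ with $\nu$. With $K=2^{(\log T)^{1-\delta}}$, we have $KM_0\le|\Omega|\le T$, and:*

1. *If the instance is colorable, there are always $T^2$ sets of size $M_0$ such that every task lies in one of them.*
2. *Otherwise, with probability $1-o(1)$, every set of size at most $KM_0$ contains at most $T$ of the listed tasks.*

*Proof.* Apply Theorem 7 with $C=10(A+2)$ and an exponent $\gamma'>0$ satisfying $\gamma'(1+1/\delta)<\gamma$. Set
$$j=\lceil\nu^{\gamma'/\delta}\rceil,\quad L=10j\lceil\log N\rceil,\quad T=p^{-L},\quad\Omega=\Omega_{L,j},\quad M_0=2^{-j}|\Omega|.$$
Then $|\Omega|\le2^LN^j\le T$. Also $\log T=O(j^{1+\delta})$, so $K\le2^{j/4}$ for large $\nu$. Sample $m$ sequences independently. Each gives one task, namely the set of elements that it covers. The running time is $T^{O(1)}2^{O(\nu^{\gamma'})}\le2^{\nu^\gamma}$.

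For part 1, take independent copies $X_1,\dots,X_L$ of the random set in Theorem 7. The set
$$\{(I,y):y_l\in X_l\text{ for all }l\in I\}$$
has size $M_0$ and contains any given task with probability at least $p^L=1/T$. So $T^2$ independent such sets miss some task with probability at most $me^{-T}<1$.

For part 2, put $t=9L/10$. Then $b(L,t)\le2^L\beta^{L/10}\le T^{-A-1}$. Since $j\le L/10$, we have $\binom tj\ge(4/5)^j\binom Lj$. By Lemma 8, a family of probability greater than $T^{-A-1}$ covers at least
$$(3/5)^j|\Omega|>2^{-3j/4}|\Omega|\ge KM_0$$
elements. Hence a fixed set of size at most $KM_0$ contains each sampled task with probability at most $T^{-A-1}$. It contains $T$ or more of them with probability at most $(mT^{-A-1})^T=T^{-T}$. There are at most $2^T$ sets, so a union bound finishes the proof. ∎

## 6 Hardness of I/O Bounds

Throughout this section we apply Theorem 9 with $A=\lceil4/\varepsilon\rceil$, $\delta=\varepsilon/2$, and $\gamma/2$ in place of $\gamma$. The graphs we build have $\log n=O(\log T)$. Hence $K/K_\varepsilon(n)\to\infty$.

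### 6.1 Non-Trivial I/O

**Theorem 10 (Main Theorem).** *For all $0<\varepsilon<1/2$ and $0<\gamma<1$, a randomized algorithm running in time $2^{\nu^\gamma}$ maps a 3-coloring instance to a pair $(G,M)$, where $G$ has in-degree at most two, such that:*

1. *If the instance is colorable, then always $J^*(G,M)\le n^\varepsilon$.*
2. *Otherwise, with probability $1-o(1)$,*
$$J^{\rm rec}\big(G,\,2^{(\log n)^{1-\varepsilon}}M\big)\ge n^{1-\varepsilon}.$$

*If $J^*$ is replaced by $J^{\rm rec}$ in part 1, the out-degree can also be made at most two.*

*Proof.* Create an input for each element of $\Omega$ that occurs in a task. For each task $\{y_1,\dots,y_t\}$, create a directed chain of $t$ new vertices, whose $i$th vertex also has $y_i$ as a parent. The last vertex of the chain is an output.

For the bounded-degree version, attach to each input a directed path of copies, one per use. Each use reads its own copy. In both versions $T^A\le n\le3T^{A+1}$, so $n^\varepsilon\ge T^4$. Set $M=M_0+3$.

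*Colorable case.* Load each of the $T^2$ sets in turn, and evaluate the remaining tasks that it contains. Two extra cells suffice for a chain. In the bounded-degree version, three suffice if we recompute each copy from its input when it is needed. Each input is written at most once. The cost is at most $T+T^2M_0\le2T^3\le n^\varepsilon$.

*Non-colorable case.* Assume the conclusion of Theorem 9(2). Consider any execution with memory $M'=\lfloor KM_0/2\rfloor\ge K_\varepsilon(n)M$. A *load* is a read from slow memory or the free first read of an input. Cut the execution into segments of $M'$ loads each, except that the last may have fewer but has at least one.

Fix a segment. Let $Z$ be the set of vertices that are in fast memory at its start or are loaded during it. Then $|Z|\le2M'\le KM_0\le T$. Let $\bar Z\subseteq\Omega$ consist of the inputs that lie in $Z$ or have a copy in $Z$, so $|\bar Z|\le KM_0$.

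Suppose the output of a chain is computed in this segment. If the chain does not meet $Z$, all its vertices are computed in the segment, and so its task lies in $\bar Z$. At most $T$ chains meet $Z$, and at most $T$ tasks lie in $\bar Z$. Thus a segment computes at most $2T$ distinct outputs.

There are therefore at least $m/(2T)$ loads, of which at most $T$ are free. The cost is at least
$$T^{A-1}/2-T\ge3T^{A-3}\ge n^{1-\varepsilon}.\qquad∎$$

**Corollary 11.** *Fix $0<\varepsilon<1/2$.*

1. *Assume (A). Every polynomial-time computable lower bound on $J^*(G,M)$ is at most $n^\varepsilon$ on infinitely many costly pairs.*
2. *Assume (A). Every polynomial-time scheduler, even one using recomputation and memory $K_\varepsilon(n)M$, spends at least $n^{1-\varepsilon}$ I/Os on infinitely many cheap pairs.*
3. *Unless $\mathrm{coNP}\subseteq\bigcap_{\gamma>0}\mathrm{NTIME}(2^{n^\gamma})$, no language in NP contains all costly pairs and no cheap pairs.*

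*Proof.* If part 1 or part 2 failed, the algorithm would separate all large cheap pairs from all large costly pairs. By Theorem 10, 3-coloring could then be decided in randomized time $2^{O(\nu^\gamma)}$ for every $\gamma>0$.

For part 3, a colorable instance yields a cheap pair for *every* choice of random bits. Given such a language, we could therefore certify non-colorability by guessing the random bits together with a certificate for the resulting pair. ∎

### 6.2 Charging for Inputs and Outputs

In the convention of Hong and Kung, inputs start in slow memory and outputs must be written there. Write $\bar J^*$ and $\bar J^{\rm rec}$ for the resulting costs. The $m$ outputs would hide the gap above, so we lengthen the tasks.

**Theorem 12.** *For all $0<\varepsilon<1/4$ and $0<\gamma<1$, there is a reduction as in Theorem 10, with in-degree at most two, such that:*

1. *If the instance is colorable, then always $\bar J^*(G,M)\le n^{1/2+\varepsilon}$.*
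2. *Otherwise, with probability $1-o(1)$, $\bar J^{\rm rec}(G,K_\varepsilon(n)M)\ge n^{1-\varepsilon}$.*

*Proof.* Replace each $y\in\Omega$ by a block of inputs $(y,1),\dots,(y,m)$. The chain of a task $E$ now has $m$ *rounds*. For each round of each chain, choose an independent uniform index $i\le m$. The round has $|E|$ vertices and reads the inputs $(y,i)$ for $y\in E$. Then $m^2\le n\le2Tm^2$, so $n^\varepsilon\ge T^8$. Set $M=mM_0+2$.

In the colorable case, load all blocks of each covering set in turn. The cost is at most $T^2mM_0+m\le2T^3m\le n^{1/2+\varepsilon}$.

For the other case, let $Z$ be a set of inputs. Call a task *$Z$-light* if at most half of one of its blocks lies in $Z$. Each round of such a task has all its inputs in $Z$ with probability at most $1/2$, independently of other rounds. There are at most $2^{Tm}$ sets $Z$. There are at most $(m+1)^{2m}\le2^{Tm}$ ways to choose one interval of rounds in each chain. By a union bound, with probability at least $1-2^{-Tm}$ the following holds for all $Z$: if we choose one interval in each $Z$-light chain, and these intervals read only from $Z$, then they have fewer than $3Tm$ rounds in total.

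Assume this and Theorem 9(2). Let $M'=\lfloor KmM_0/4\rfloor\ge K_\varepsilon(n)M$. Cut an execution with memory $M'$ into segments of $M'$ loads. Let $Z$ be the inputs present in fast memory at some time in a given segment, so $|Z|\le2M'$. At most $4M'/m\le KM_0$ blocks have more than half their inputs in $Z$. Hence at most $T$ tasks are not $Z$-light.

In each chain, the rounds completed for the first time during the segment are consecutive. All but possibly the first read only from $Z$. So the segment completes at most $Tm+3Tm+m\le5Tm$ new rounds. There are $m^2$ rounds and $M'\ge m$, so the number of loads is at least
$$M'\Big(\frac m{5T}-1\Big)\ge\frac{m^2}{6T}\ge n^{1-\varepsilon}.\qquad∎$$

## 7 Conclusion

Under assumption (A), no efficient method, spectral or otherwise, approximates the non-trivial I/O of arbitrary computation graphs within $n^{1-\varepsilon}$, even with almost polynomial slack in memory. Guarantees for automatic methods must therefore rely on structure, such as regular loops, or bounded out-degree without recomputation. We do not know whether P ≠ NP suffices for this result, whether the slack can be made polynomial, or whether the exponent $1/2$ in Theorem 12 is optimal.

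## A Polynomial Encoding of 3-Coloring

We prove Lemma 1. We use the line-point test of Arora and Sudan [4], in the following form.

**Theorem 13 (Harsha, Kumar, Saptharishi and Sudan [15]).** *There is a constant $c\in(0,1]$ with the following property. Let $\mathbb F$ be a finite field of size $Q$, and let $1>\zeta>(D'/Q)^c$. Suppose that $\xi:\mathbb F^h\to\mathbb F$ is a function and that each affine line $\ell$ carries a polynomial $P_\ell$ of degree at most $D'$. If $\Pr_{x,\,\ell\ni x}[P_\ell(x)=\xi(x)]\ge\alpha>\zeta$, then some polynomial of degree at most $D'$ agrees with $\xi$ on at least an $\alpha-\zeta$ fraction of $\mathbb F^h$.*

*Proof of Lemma 1.* Let $Q$ be the least power of 4 that is at least $\nu^{8/c}$. Then $\mathbb F$ contains three cube roots of unity, which we use as colors. Let $b=\lceil\nu^{1/s}\rceil$ and $h=2sb$. The variables form $2s$ blocks of $b$ each, written $y=(y^1,\dots,y^s)$ and $z=(z^1,\dots,z^s)$.

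After adding isolated vertices, identify the vertices of the instance with the set $Z\subseteq\mathbb F^{sb}$ of $s$-tuples of standard unit vectors. Let $E(y,z)$ be the polynomial that is linear and homogeneous in each block and equals the adjacency indicator on $Z\times Z$.

Let $\mathfrak a$ be the ideal generated by the following polynomials, for every block $t$:
$$t_it_j\ (i\ne j),\qquad t_i^2-t_i,\qquad\textstyle\sum_it_i-1.$$
These vanish on $Z\times Z$. Conversely, every polynomial of degree at most $4s$ that vanishes on $Z\times Z$ is a combination of them with multipliers of degree at most $4s$. To see this, use the quadratic generators to leave at most one variable per block in each monomial. Then multiply each monomial by $\sum_it_i$ for every missing block. The result is linear and homogeneous in each block, and its coefficients are its values on $Z\times Z$. So it is zero.

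*The equations.* We seek $P_1$ and $P_2$ of degree at most $s$ such that:

- for each $i\le s$, $P_1$ lies in the ideal generated by the block $y^i$, and $P_2$ lies in the ideal generated by the block $z^i$;
- $P_1-P_2$ lies in the ideal generated by the coordinates of $y-z$;
- $P_1^3-1$ and $E\cdot(P_1^2+P_1P_2+P_2^2)$ lie in $\mathfrak a$.

The first condition and the degree bound force $P_1$ to depend only on $y$, and $P_2$ only on $z$. The second makes them the same function. For cube roots of unity $\omega$ and $\omega'$, we have $\omega^2+\omega\omega'+\omega'^2=0$ exactly when $\omega\ne\omega'$. So the third condition makes this function a proper coloring of $Z$. Conversely, the block-multilinear extension of a proper coloring satisfies all three conditions with multipliers of degree at most $4s$.

Express each membership $F=\sum_{l=1}^ag_lC_l$, where the $g_l$ are the generators, by the equations
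$$\Sigma_1=g_1C_1,\qquad\Sigma_l=\Sigma_{l-1}+g_lC_l\quad(2\le l\le a),\qquad\Sigma_a=F.$$
Here $C_l$ and $\Sigma_l$ are new unknowns of degree at most $D$. There are $O(b^2)=O(\nu^{2/s})$ unknowns and equations. Each equation involves at most three unknowns and is at most cubic in them. After substituting polynomials that obey the degree bounds, it has degree at most $2D$. The system has a solution exactly when the instance is colorable. This proves part 1.

*From subspaces to lines.* Suppose that the instance is not colorable, and let $\alpha$ be the agreement probability in part 2. For $x\ne0$, let $\xi(x)\in\mathbb F^k$ be a most frequent value of $P_H(x)$ among the assigned subspaces $H\ni x$. Define $\xi$ arbitrarily wherever this does not apply.

Given $x$, the pair $(H,H')$ is a uniform edge of a Grassmann graph on $\mathbb F^h/\langle x\rangle$. Apply (1) to the indicator of each value of $P_H(x)$ and sum. This gives
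$$\Pr_{x,\,H\ni x}[H\text{ is assigned and }P_H(x)=\xi(x)]\ge\alpha-1/Q.$$

Choose a uniform line $\ell$ with $x\in\ell\subseteq H$ and $0\notin\ell$. Given $\ell$, the point $x$ and the subspace $H$ are independent. So we can fix one subspace $H(\ell)$ for each such line without lowering the probability. Let $P_\ell$ be the restriction of its tuple to $\ell$. Use the zero tuple if there is none, or if $0\in\ell$. Lines through the origin are an $o(1)$ fraction of all lines. Hence, for a uniform incident pair $(x,\ell)$, with probability at least $\alpha-o(1)$,
$$P_\ell(x)=\xi(x)\quad\text{and}\quad\Phi(x,\xi(x))=0\ \text{ for every equation }\Phi.\tag{8}$$

*List decoding.* Put $\zeta=\nu^{-2}$. For each coordinate $i$, let $\mathcal P_i$ be the set of polynomials that obey the $i$th degree bound and agree with $\xi_i$ on at least a $\zeta$ fraction of points. Distinct polynomials agree on at most a $D/Q$ fraction, so inclusion–exclusion gives $|\mathcal P_i|\le2/\zeta$. Let $B_i$ be the union of their agreement sets. We claim that
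$$\Pr[P_{\ell,i}(x)=\xi_i(x)\text{ and }x\notin B_i]\le3\zeta.\tag{9}$$

To prove this, replace $\xi_i$ on $B_i$ by independent uniform values. By Hoeffding's inequality [17], a fixed polynomial matches the new values at $\zeta Q^h$ or more points with probability at most $\exp(-\zeta^2Q^h/2)$. There are at most $Q^{(h+1)^D}$ polynomials, so for some choice of values none does. Outside $B_i$, every polynomial obeying the degree bound matches $\xi_i$ at fewer than $\zeta Q^h$ points. Thus the modified function has agreement less than $2\zeta$ with every such polynomial. By Theorem 13, it passes the line test with probability less than $3\zeta$. It equals $\xi_i$ outside $B_i$, which proves (9).

Since $k\zeta=o(1)$, with probability at least $\alpha-o(1)$ both (8) holds and $x\in\bigcap_iB_i$. For such an $x$, we can choose a polynomial from each $\mathcal P_i$ so that the resulting tuple satisfies every equation at $x$. The system has no solution. So some equation, with at most three listed polynomials substituted, becomes a nonzero polynomial that vanishes at $x$. By the Schwartz–Zippel lemma, the fraction of points at which this can happen is at most
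$$O(b^2)\cdot(2/\zeta)^3\cdot\frac{2D}Q=O(\nu^7/Q)=o(1).$$
Therefore $\alpha=o(1)$. ∎
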